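# Wild attractors for piecewise affine interval maps

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that a Lorenz map made of three straight segments, with slopes $4$, $1/2$ and $2$, can be topologically exact, have only hyperbolic repelling periodic orbits, and still attract Lebesgue almost every point to a minimal Cantor set. Such a map has no absolutely continuous invariant probability measure. Wild attractors therefore need no critical point. We also construct a topologically exact map with at most eight affine branches, uniformly expanding along its periodic orbits, whose wild attractor has positive Lebesgue measure.

## 1 Introduction

The irregular phenomena in the metric theory of interval maps are usually attributed to critical points. A transitive quadratic map may lack an absolutely continuous invariant probability measure (a.c.i.p.) [Joh,1987]. A unimodal map with a critical point of high order may even have a *wild attractor* [BruKelNowStr,1996]. This is a compact set $\Lambda$ for which $\{x : \omega(x)=\Lambda\}$ has positive Lebesgue measure but is meagre. The question whether such sets exist goes back to Milnor [Mil,1985]. They do not occur in the quadratic family [Lyu,1994].

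For maps with nonvanishing derivative the known results point the other way. Homburg [Hom,1996] considered continuous multimodal maps with $\ln|Df|$ Lipschitz. He proved that if such a map is at most finitely often renormalizable, then the multipliers of its periodic orbits tend to infinity with the period. If moreover all periodic orbits are hyperbolic repelling, then some iterate is expanding, so that there is an a.c.i.p. by [LasYor,1973]. He also showed that Cantor limit sets have measure zero. Galeeva, Martens and Tresser [GalMarTre,1994] conjectured that every continuous piecewise affine map without periodic attractors has an expanding iterate.

The theorem of Lasota and Yorke does not require continuity, and many piecewise smooth maps of interest, Lorenz maps among them, are discontinuous. One is thus led to ask whether a nonvanishing derivative by itself turns topological expansion into metric expansion. We show that it does not.

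A *Lorenz map* is an interval map with one jump that is continuous and increasing on either side of it. A map $f:I\to I$ is *topologically exact* if every nondegenerate interval is mapped onto $I$ by some iterate. For $(c,v)$ near $(2/3,0)$ with $v>0$, consider on $I=[v,(1+c)/2)$ the Lorenz map

$$
f_{c,v}(x)=\begin{cases}4x, & v\le x\le 1/7,\\ (1+x)/2, & 1/7\le x<c,\\ 2(x-c)+v, & c\le x<(1+c)/2.\end{cases}
$$

**Theorem 1.1** *There are uncountably many $(c,v)$ for which $f=f_{c,v}$ has the following properties.*

1. *$f$ is topologically exact. Every periodic orbit has multiplier at least $2$, and infinitely many have multiplier at most $4$.*
2. *The closure $\Lambda$ of the orbit of $c$ is a minimal Cantor set of measure zero, and $\omega(x)=\Lambda$ for Lebesgue almost every $x$. Hence $\Lambda$ is a wild attractor and $f$ has no a.c.i.p.*
3. *There is an invariant probability measure $\mu$ on $\Lambda$ such that, for Lebesgue almost every $x$,*
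$$\frac1t\sum_{i<t}\delta_{f^i(x)}\to\mu \quad\text{and}\quad \frac1t\ln Df^t(x)\to0 .$$

Three is the least possible number of pieces, since a surjective Lorenz map with two affine pieces has an a.c.i.p. [DinFanYu,2010]. By [Par,1966], the maps of theorem 1.1 are topologically conjugate to expanding maps of constant slope.

Continuous piecewise affine maps with nonzero slopes are never infinitely renormalizable [MarTre,1994], [LopSno,1997]; see also [AlsLopSno,1998]. This fails as well.

**Theorem 1.2** *For some $(c,v)$ the map $f=f_{c,v}$ is infinitely renormalizable in the following sense. There are intervals $J_n$ shrinking to $c$ and integers $p_n,q_n$ such that $f^{p_n}$ to the left of $c$ and $f^{q_n}$ to the right of $c$ form a Lorenz map of $J_n$ whose two branches have overlapping images.*

The maps $f_{c,v}$ have a corner, and their multipliers do not tend to infinity. If more jumps are allowed, both features can be removed and the attractor can be made fat.

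**Theorem 1.3** *There are a topologically exact interval map $f$ with at most eight increasing affine branches, a number $\lambda>1$, and a Cantor set $K$ of positive Lebesgue measure with the following properties. Every periodic point $p$ of period $n$ satisfies $Df^n(p)\ge\lambda^n$. Lebesgue almost every point $x$ is eventually mapped into $K$ and has $\omega(x)=K$.*

To our knowledge these are the first wild attractors for interval maps with finitely many affine or smooth pieces and derivative bounded away from zero. The closest earlier examples are the piecewise linear maps of Bruin and Todd [BruTod,2015], which have infinitely many pieces and imitate a critical point. For the general theory of attractors of discontinuous interval maps see [KelStP,2001], [BraPalPin,2015]. We prove nothing here about continuous maps or about typical parameters. We do not know whether one jump suffices when both branches are smooth.

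The mechanism behind theorem 1.1 is the following. The left branch of $f$ contracts toward a fixed point which lies beyond the jump, and so is not a fixed point of $f$. Thanks to the corner, the same branch also has a repelling fixed point. We choose parameters for which a return map to a small interval around $c$ has this shape again, and so on at infinitely many scales. Each of the small intervals is allowed to leak slightly, which makes $f$ exact. A typical orbit performs a random walk on the scales, with a drift toward the small ones. Leaking intervals are an idea of Johnson [Joh,1987], and the use of a random walk comes from [BruKelNowStr,1996].

Section 2 fixes notation. Section 3 constructs the parameters and proves theorem 1.2. Section 4 studies the random walk, and section 5 completes the proof of theorem 1.1. Section 6, which can be read independently, proves theorem 1.3.

## 2 Prerequisites

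Unless stated otherwise, intervals are closed on the left and open on the right. When taking closures we extend $f$ continuously to the right endpoint of $I$. We write $f^i(c-)$ for the left limit of $f^i$ at $c$. Put

$$A(x)=\min\{4x,\ (1+x)/2\}.$$

This is an increasing concave homeomorphism of $\mathbb R$ with a corner at $1/7$. It fixes $0$ and $1$ and moves the points between them to the right. We have $f=A$ to the left of $c$.

An interval $J$ is a *branch* of $f^k$ if each of $J,\dots,f^{k-1}(J)$ lies in $\{x<c\}$ or in $\{x\ge c\}$. The distortion of $f^k$ on $J$ is the ratio of its largest and smallest slopes there.

**Lemma 2.1** *Let $J$ be a branch of $f^k$, with distortion $\Delta$. For $i\le k$, the map $f^i$ is increasing and concave on $J$, with distortion at most $\Delta$. If $J'$ is an initial subinterval of $J$, then*

$$\frac1\Delta\,\frac{|f^k(J')|}{|f^k(J)|}\le\frac{|J'|}{|J|}\le\frac{|f^k(J')|}{|f^k(J)|}.$$

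PROOF. Each factor $Df\circ f^i$ in the chain rule is positive and nonincreasing on $J$. ∎

## 3 Renormalization

Fix a sequence $M_n\in\{5,6\}$, $n\ge0$. Declare each level $n$ to be either *closed* or *open*, with level $0$ closed. The open levels will be the ones that leak. Let $N_0=1$ and

$$N_{n+1}=\begin{cases}2M_n+3,& n\text{ closed},\\ N_n+2M_n-1,& n\text{ open}.\end{cases}$$

Then $N_n\ge13$ for $n\ge1$. Given numbers $s_n,v_n$ with

$$|s_n-\tfrac23|\le10^{-3},\qquad |v_n|\le10^{-3},\tag{1}$$

define

$$e_n=2^{-N_n}(s_n-v_n),\qquad c_n=1-e_n,\qquad d_n=1-2e_n,\qquad u_n=1-\tfrac12e_n,$$

$$a_n=\frac{1-s_n}{3},\qquad \ell_n=\frac{7s_n-4}{3},\qquad r_n=\frac{s_n+v_n}{2},\qquad \delta_{n+1}=\frac{v_n-a_n}{\ell_n}.$$

The last four numbers are close to $1/9$, $2/9$, $1/3$ and $-1/2$. More precisely, (1) gives

$$0.110<a_n<0.112,\quad 0.219<\ell_n<0.225,\quad 0.332<r_n<0.335,\quad -0.515<\delta_{n+1}<-0.485.\tag{2}$$

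Also $d_n>0.33$, so that $A(d_n)=c_n$ and $A(c_n)=u_n$. Define affine maps

$$B_n(x)=v_n+2^{N_n}(x-c_n),\qquad Y_n(x)=s_n+2^{N_n-1}(x-1),\qquad \psi_n(x)=Y_n^{-1}(a_n+\ell_nx).$$

On $[1/7,\infty)$ we have $Y_n=B_n\circ A$, and $Y_n$ maps $[d_n,c_n)$ onto $[v_n,r_n)$. The slope of $\psi_n$ is $2^{1-N_n}\ell_n$, and $\psi_n(\delta_{n+1})=d_n$.

The next identity says that $A$ reproduces itself.

**Lemma 3.1** *For $x\ge-1/4$,*

$$A^{N_n}(a_n+\ell_nx)=\psi_n(A(x)).\tag{3}$$

PROOF. Drop the index and put $y=a+\ell x$. Then $y>1/28$ by (2), and $y=1/7$ exactly when $x=1/7$.

If $x\ge1/7$, then $A^N(y)=1-2^{-N}(1-y)$. Since $a+\ell=2s-1$,
$$Y(A^N(y))=s-\tfrac12(1-y)=a+\tfrac12\ell(1+x).$$

If $x\le1/7$, then $A(y)=4y>1/7$, so $A^N(y)=1-2^{1-N}(1-4y)$. Since $3a=1-s$,
$$Y(A^N(y))=s-1+4y=a+4\ell x.\qquad∎$$

**Lemma 3.2** *There are $s_n,v_n$ satisfying (1) such that, for all $n\ge0$,*

$$s_n=\tfrac13\,(2+v_n+2\ell_ne_{n+1}),\tag{4}$$

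$$4^{M_n}v_n=\begin{cases}a_n+\tfrac14\ell_nv_{n+1},& n\text{ closed},\\ \delta_n-2^{2-N_n}\ell_n(c_{n+1}-v_{n+1}),& n\text{ open}.\end{cases}\tag{5}$$

PROOF. The sequences satisfying (1) form a compact convex set in the product topology. On this set, the right side of (4) is within $10^{-3}$ of $2/3$, because $0<e_{n+1}<2^{-13}$. The right side of (5) lies in $(0.1,0.12)$ at closed levels and in $(-0.52,-0.48)$ at open levels, while $4^{-M_n}<10^{-3}$. So (4) and (5) are the fixed point equations of a continuous map of this set into itself. The Schauder–Tychonoff theorem gives a solution. ∎

Fix a solution. Then $v_n>0$ at closed levels and $v_n<0$ at open levels. Equation (4) is equivalent to $a_n+\ell_nc_{n+1}=r_n$, that is, to
$$\psi_n(c_{n+1})=c_n .$$

Let $f=f_{c_0,v_0}$. We say that the point $\psi_0\circ\dots\circ\psi_{n-1}(x)$ has *level $n$ coordinate* $x$. The jump $c$ has level $n$ coordinate $c_n$ for every $n$. Intervals written in these coordinates are regarded as subsets of $I$.

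Let $E_n=[c_n,u_n)$ at level $n$. Then $E_{n+1}$ is an initial subinterval of $E_n$, and

$$\frac{|E_{n+1}|}{|E_n|}=\frac{2\ell_ne_{n+1}}{s_n-v_n}<e_{n+1}.\tag{6}$$

Put $p_0=q_0=1$ and

$$p_{n+1}=(N_n+1)p_n+q_n,\qquad q_{n+1}=\begin{cases}q_n+(M_n+N_n)p_n,& n\text{ closed},\\ q_n+M_np_n+p_{n-1},& n\text{ open}.\end{cases}$$

**Proposition 3.3** *In the level $n$ coordinate the following holds.*

1. *The interval $[-1/4,c_n)$ is a branch of $f^{p_n}$, on which $f^{p_n}=A$. For $n=0$ this interval is to be replaced by $[v_0,c_0)$.*
2. *The interval $E_n$ is a branch of $f^{q_n}$, on which $f^{q_n}=B_n$.*

PROOF. For $n=0$ this is the definition of $f$. Assume it holds up to level $n$. We work in the level $n$ coordinate and write $M,N,\psi$ for $M_n,N_n,\psi_n$.

*The left branch.* Let $-1/4\le x<c_{n+1}$ and $y=a_n+\ell_nx$. Then $0.05<y<r_n$, so $\psi(x)\in[d_n,c_n)$. The map $f^{p_n}$ takes $\psi(x)$ into $E_n$, and $f^{q_n}$ then takes it to $y$. By (3) and (6),
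$$A^N(y)=\psi(A(x))<\psi(u_{n+1})<A(c_n).$$
Hence $y,A(y),\dots,A^{N-1}(y)$ lie in $[y,c_n)$, and $N$ further applications of $f^{p_n}$ lead to $\psi(A(x))$. This proves the first item at level $n+1$.

*The right branch.* We shall find a branch $J$ of $f^{q_{n+1}-q_n}$ with left endpoint $v_n$ which is mapped affinely, with slope $2^{N_{n+1}-N}$, onto $\psi[v_{n+1},b)$ for some $b>r_{n+1}$. This is enough. Indeed, the composition of $B_n$ with this affine map has slope $2^{N_{n+1}}$ and sends $c_n$ to $\psi(v_{n+1})$, so it equals $\psi B_{n+1}\psi^{-1}$. Since $B_{n+1}[c_{n+1},u_{n+1})=[v_{n+1},r_{n+1})$, the map $B_n$ sends $E_{n+1}$ into $J$.

Suppose $n$ is closed. Take
$$J=4^{-M}\big(a_n+\ell_n[\tfrac14v_{n+1},\tfrac17)\big).$$
Its left endpoint is $v_n$ by (5). On $J$ we have $A^M(x)=4^Mx$. By (3), $A^{M+N}$ maps $J$ affinely onto $\psi[v_{n+1},4/7)$, with slope $2^{2M+3-N}$. All the intermediate images lie in $[v_n,c_n)$, so this map is $f^{(M+N)p_n}$.

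Suppose $n$ is open. Since $4^{M-1}v_n>-1/4$, we have $f^{Mp_n}(x)=4^Mx$ on $[v_n,0)$. By (5), the interval
$$X_n=[4^Mv_n,\delta_n)$$
is nonempty and has length less than $2^{-N}$. In the level $n-1$ coordinate it is shorter still and ends at $d_{n-1}$, so it lies in $(1/7,c_{n-1})$. There $f^{p_{n-1}}$ has slope $1/2$ and sends $d_{n-1}$ to the jump. In the level $n$ coordinate this reads
$$f^{p_{n-1}}(x)=c_n+\tfrac12(x-\delta_n),\qquad x\in X_n.$$
By (5) it follows that

$$f^{p_{n-1}}(X_n)=\psi[v_{n+1},c_{n+1}).\tag{7}$$

Take $J=4^{-M}X_n$. The total slope is $2^{2M-1}$, as required. ∎

PROOF OF THEOREM 1.2. Declare all levels closed, and let $J_n=[v_n,u_n)$ at level $n$. By proposition 3.3, the two sides of $J_n$ are mapped onto $[4v_n,u_n)$ and $[v_n,r_n)$. These intervals lie in $J_n$ and overlap. The $J_n$ shrink to $c$ because each $\psi_n$ has slope less than $1/4$. ∎

## 4 An induced Markov map

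In this section and the next, every level $n\ge1$ is open. In the level $n$ coordinate put

$$D_n=[d_n,c_n)\quad(n\ge0),\qquad P_n=[0,c_n),\quad Q_n=[v_n,0)\quad(n\ge1).$$

Put also $H_n=D_n\setminus P_{n+1}$ and $Q_0=[v_0,A^{-M_0-1}(c_0))$. We call these intervals *states*, and their index is their *level*. The state $H_n$ is an initial subinterval of $D_n$, and by (2)

$$0.3<\frac{|H_n|}{|D_n|}=\frac{a_n-v_n}{r_n-v_n}<0.35.\tag{8}$$

The intervals $F_{n,j}=A^{-j}(D_n)$, $j\ge0$, tile $(0,c_n)$ at level $n$. The map $f^{jp_n}=A^j$ sends $F_{n,j}$ onto $D_n$. For $n=0$ we use this only inside $I$.

Up to countably many points, we now divide each state into pieces, each of which is a branch of an iterate of $f$ that maps it onto a state.

**(D)** The state $D_n$ is the union of $H_n$ and $P_{n+1}$. Here the iterate is the identity.

**(P)** The state $P_n$ is tiled by the $F_{n,j}$, each of which is mapped onto $D_n$.

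**(H)** At level $n+1$ we have $H_n=[\delta,0)$ with $\delta=\delta_{n+1}$. This interval is tiled by the intervals $4^{-i}[\delta,\delta/4)$, $i\ge0$. The $i$th of them is mapped affinely onto $[\delta,\delta/4)$ by $f^{ip_{n+1}}$. Then $f^{p_n+q_n}$ maps it affinely onto $[v_n,y_n)$ at level $n$, where $y_n=a_n+\ell_n\delta/4$.

By (3), $A^{N_n}(y_n)=d_n$. Hence $[v_n,y_n)$ consists of $Q_n$ and of whole intervals $F_{n,j}$ with $j>N_n$, and we map the latter onto $D_n$. For $n=0$ these are the $F_{0,j}$ with $2\le j\le M_0$, because $A^{M_0+1}(v_0)=\psi_0(v_1)\in D_0$.

At level $n$ we have $|Q_n|\le10^{-3}$ and $y_n-v_n=\frac34(a_n-v_n)>0.08$. So the pieces sent to $Q_n$ make up less than $0.02$ of $H_n$.

**(Q)** For $n\ge1$, the map $f^{M_np_n}$ sends $Q_n$ affinely onto $X_n\cup H_{n-1}$. By (7), $f^{p_{n-1}}$ sends $X_n$ affinely onto $Q_{n+1}\cup P_{n+1}$. The state $Q_0$ is a part of $F_{0,M_0+1}$, and $f^{M_0+1}$ sends it onto $Q_1\cup P_1$.

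Thus all but countably many $x\in D_0$ determine a sequence of states $S_0=D_0,S_1,S_2,\dots$. The points that share their first $k$ pieces with $x$ form an interval, the *cylinder* of depth $k$. An iterate of $f$, the *cylinder map*, sends it onto $S_k$. The number of iterates used tends to infinity with $k$, since no point lies in all the $D_n$.

Let $\zeta_n\in P_n$ be the point with level $n$ coordinate $4/7$.

**Lemma 4.1** *A cylinder map onto $H_n$ or $Q_n$ is affine. A cylinder map onto $P_n$ or $D_n$ is affine or has exactly one corner, at which the slope drops by a factor $8$. This corner is mapped to $\zeta_n$ in the case of $P_n$, and to $\zeta_{n+1}$ in the case of $D_n$.*

PROOF. Write $N=N_n$. Taking $x=1/7$ in (3) gives, at level $n$,
$$A^N(1/7)=A^{N-1}(4/7)=\zeta_{n+1}\in D_n.$$
So $1/7\in F_{n,N}$ and $4/7\in F_{n,N-1}$. Therefore $A^j$ is affine on $F_{n,j}$ for $j<N$. For $j\ge N$ it has exactly one corner there, which is mapped to $\zeta_{n+1}$.

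We argue by induction on the depth. In a step (D), a possible corner goes to $P_{n+1}$ and not to $H_n$. In a step (P), an existing corner belongs to the piece $F_{n,N-1}$. On this piece no new corner arises, and the old one is carried to $\zeta_{n+1}$. On the other pieces there is no old corner and at most one new one. Steps (H) and (Q) start from an affine cylinder map and use at most one of the maps $A^j|_{F_{n,j}}$, all their other factors being affine. The only corner this can create is mapped to $\zeta_{n+1}$, in $D_n$ or, for the step from $Q_0$, in $P_1$. ∎

**Proposition 4.2** *For Lebesgue almost every $x\in D_0$, the level of $S_k$ tends to infinity with $k$.*

PROOF. Use normalized Lebesgue measure on $D_0$ as probability, and put

$$V(P_n)=10\cdot2^{-n},\qquad V(D_n)=9\cdot2^{-n},\qquad V(H_n)=12\cdot2^{-n},\qquad V(Q_n)=30\cdot2^{-n}.$$

Condition on a cylinder of depth $k$ whose state $S_k$ has level $n$. By lemma 2.1 and (8), the state $D_n$ is followed by $H_n$ with probability at most $0.35$. By lemma 4.1, the state $H_n$ is followed by $Q_n$ with probability at most $0.02$. The conditional expectation of $2^nV(S_{k+1})$ is therefore at most

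- $9$, if $S_k=P_n$;
- $0.35\cdot12+0.65\cdot5=7.45$, if $S_k=D_n$;
- $0.02\cdot30+0.98\cdot9=9.42$, if $S_k=H_n$;
- $\max\{24,15,5\}=24$, if $S_k=Q_n$.

In each case this is at most $0.9\cdot2^nV(S_k)$. So the expectation of $V(S_k)$ is at most $9\cdot0.9^k$, and $\sum_kV(S_k)<\infty$ almost surely. ∎

**Proposition 4.3** *The map $f$ is topologically exact.*

PROOF. By lemmas 2.1 and 4.1 and by (8), a step (D) multiplies the length of a cylinder by at most $1-0.3/8$. A step (H) multiplies it by at most $3/4$, and so does a step from $Q_n$ to $Q_{n+1}$ with $n\ge1$. Every infinite sequence of states contains infinitely many steps of these kinds. Hence nested cylinders shrink to points, and every subinterval of $D_0$ contains a cylinder.

Every orbit enters $D_0$, and $f$ is increasing and continuous on a right neighbourhood of each point. So every interval has an iterate containing a state. Following the transitions

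$$P_n\to D_n\to H_n\to Q_n\to H_{n-1}\to\dots\to H_0\to D_0,\qquad Q_0\to P_1,$$

we see that it has an iterate containing $D_0$.

Now $f(D_0)=E_0$ and $f^2(D_0)=[v_0,r_0)\supset F_{0,2}\cup F_{0,3}$. Thus $f^k(D_0)\supset D_0$ for $k=4$ and $k=5$, hence for all large $k$. By (3), $A(r_0)=\psi_0(u_1)>c_0$, so $r_0>d_0$ and $I=D_0\cup f(D_0)\cup f^2(D_0)$. Therefore $f^k(D_0)=I$ for large $k$. ∎

## 5 Proof of the main theorem

Let $n\ge1$. A *left $n$-block* is an orbit segment of $p_n$ points that starts in $P_n$. A *right $n$-block* is an orbit segment of $q_n$ points that starts in $E_n$. The proof of proposition 3.3 shows the following.

- **(a)** An orbit segment of $p_{n+1}$ points that starts in $[-1/4,c_{n+1})$ at level $n+1$ consists of $N_n+1$ left $n$-blocks and one right $n$-block.
- **(b)** For $n\ge2$, a right $(n+1)$-block consists of a right $n$-block, then $M_n$ segments of $p_n$ points that start in $[-1/4,0)$ at level $n$, and then a left $(n-1)$-block.

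So for $m\ge3$ every $m$-block splits into blocks of levels $m-1$ and $m-2$. Likewise, the orbit segment used in a transition from a state of level $m\ge2$ splits into blocks of levels $m$ and $m-1$.

Call $x$ *captured* if, for every $n\ge1$, some tail of its orbit is a concatenation of blocks of levels $n$ and $n+1$. Every orbit enters $D_0$, and preimages of null sets are null. So proposition 4.2 shows that almost every $x\in I$ is captured.

All $n$-blocks lie in the set

$$\Omega_n=\bigcup_{i<p_n}f^i(P_n)\ \cup\ \bigcup_{i<q_n}f^i(E_n).$$

Lemma 5.1 below shows that the total length of these intervals tends to $0$.

PROOF OF THEOREM 1.1. *The attractor.* The points $f^{q_n}(c)$ tend to $c$ from the left, and the points $f^{p_n}(c-)$ tend to $c$ from the right. In particular both one-sided orbits of $c$ are infinite.

Since $f^{p_n}(D_n)=E_n$, an orbit that accumulates on $c$ from the left also does so from the right. By right continuity, every orbit that accumulates on $c$ therefore has a limit set containing $\Lambda$. Applied to the orbit of $c$, this gives $\Lambda=\omega(c)$, so $\Lambda$ is perfect. It also contains the points $f^i(c-)$.

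The point $c$ lies in every $E_m$. Hence, for each $n$, arbitrarily long initial segments of its orbit are concatenations of blocks of levels $n$ and $n+1$. It follows that $\Lambda\subset\overline{\Omega_n\cup\Omega_{n+1}}$. So $|\Lambda|=0$, and $\Lambda$ is a Cantor set.

Blocks of high level start close to $c$, so the orbit of $c$ visits each neighbourhood of $c$ with bounded gaps. By continuity, the orbit of any point of $\Lambda$ either hits $c$ or accumulates on it. It is therefore dense in $\Lambda$, and $\Lambda$ is minimal.

Let $x$ be captured. Its orbit accumulates on $c$, so $\omega(x)\supset\Lambda$. Each of the intervals forming $\Omega_n$ has an endpoint in $\Lambda$, and their lengths tend to $0$. So $\omega(x)=\Lambda$.

By proposition 4.3 and Baire's theorem, a residual set of points has dense orbits. Thus $\Lambda$ is wild. By Poincaré recurrence an a.c.i.p. would be carried by $\Lambda$, which is impossible. This proves the second item.

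*Periodic orbits.* No periodic orbit contains $c$ or $1/7$, since the orbit of $1/7$ contains every $\zeta_n$. Near a point of period $k$, the map $f^k$ is therefore affine, and its slope is a power of $2$. A slope at most $1$ would contradict exactness. For each $n\ge1$, the point with level $n$ coordinate $0$ is fixed by $f^{p_n}$, with derivative $4$. This proves the first item.

*Statistics.* We have $9n\le N_n=O(n)$ and $p_{n+1}\ge N_np_n$. Also $q_{n+1}\le q_n+7p_n$ for $n\ge1$, so $q_{n+1}=O(p_n)$.

Let $\varphi$ be a Lipschitz function, and let $\bar\varphi_n$ be its average over one left $n$-block. By lemma 5.1, its sum over any orbit segment of $p_n$ points starting in $[-1/4,c_n)$ at level $n$ is $p_n\bar\varphi_n+O(1)$. By (a),

$$|\bar\varphi_{n+1}-\bar\varphi_n|=O\Big(\frac{q_n}{p_{n+1}}+\frac1{p_n}\Big)=O(n^{-2}).$$

So $\bar\varphi_n$ converges to a limit $\mu(\varphi)$. By (b), all but $q_n+p_{n-1}=o(p_n)$ points of a right $(n+1)$-block belong to segments of the kind just considered. Hence the averages over all $n$-blocks converge uniformly to $\mu(\varphi)$. The empirical measures of every captured point thus converge to one probability measure $\mu$ on $\Lambda$.

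Neither one-sided orbit of $c$ is periodic, so return times to small neighbourhoods of $c$ are long. Therefore $\mu(\{c\})=0$. So $f$ is continuous $\mu$-almost everywhere, and $\mu$ is invariant.

The derivative along a left $n$-block is $4$ or $1/2$. Along a right $n$-block it is $2^{N_n}$, and $N_n/q_n\to0$. So captured points have Lyapunov exponent $0$. This proves the third item.

*The number of parameters.* The pair $(c,v)$ determines $(s_0,v_0)$. If $(s_n,v_n)$ is known, then (5) determines $M_n$ from the size of $v_n$. Equations (4) and (5) then determine $e_{n+1}$ and $v_{n+1}$, hence $s_{n+1}$. So different sequences $(M_n)$ give different parameters. ∎

For an interval $J\subset[-1/4,c_n)$ at level $n$, put $\nu_n(J)=\sum_{i<p_n}|f^i(J)|$, with lengths measured in $I$. Put

$$L_n=\nu_n(P_n),\qquad R_n=\sum_{i<q_n}|f^i(E_n)|.$$

**Lemma 5.1** *We have $\nu_n(J)\le9L_n|J|$, where $|J|$ is measured at level $n$. Moreover $L_n\to0$ and $R_n\to0$.*

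PROOF. By lemma 2.1, the density of $\nu_n$ is nonincreasing and varies by a factor at most $8$. Since $c_n>0.99$, this gives the first statement. It also gives $\nu_n([1/10,c_n))\le0.9L_n$.

The left $n$-blocks that make up a left $(n+1)$-block start in $P_{n+1}$ and in the intervals $A^j[a_n,r_n)$, $0\le j<N_n$. These intervals are pairwise disjoint, because $A(a_n)=4a_n>r_n$ and $P_{n+1}\subset A^{N_n}[a_n,r_n)$. They lie in $[1/10,c_n)$. Hence
$$L_{n+1}\le0.9L_n+R_n .$$

Next we use (b), for $n\ge2$. The maps $f^i$, $i\le q_n$, are affine on $E_n$ by lemma 2.1. So by (6) the right $n$-blocks contribute at most $2^{-N_n}R_n$ to $R_{n+1}$. The middle segments start in the intervals $4^{-j}X_n$, $1\le j\le M_n$, whose total length at level $n$ is less than $2^{-N_n}$. The last block starts in $X_n$, whose length at level $n-1$ is less than $2^{-N_n}$. Hence
$$R_{n+1}\le2^{-N_n}(R_n+9L_n+9L_{n-1})\le0.002\,(R_n+L_n+L_{n-1}).$$

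The numbers $m_n=L_n+2R_n$ therefore satisfy $m_{n+1}\le0.91\max\{m_n,m_{n-1}\}$. ∎

## 6 Limit sets of positive Lebesgue measure

This section proves theorem 1.3. We start from an interval exchange of the type introduced by Veech [Vee,1969], and blow up one backward orbit. Blowing up a full orbit is the usual way to produce wandering intervals; see [CamGut,1997]. Blowing up only half of it leaves room for a branch that makes the map exact.

Put $\chi_\gamma(x)=(-1)^{\lfloor x\rfloor-\lfloor x-\gamma\rfloor}$, which depends only on $x$ modulo $1$ and on $\gamma$ modulo $2$. On $X=(\mathbb R/\mathbb Z)\times\{\pm1\}$ define
$$T_{\alpha,\gamma}(x,\sigma)=(x+\alpha,\ \chi_\gamma(x)\sigma).$$

For even $k$, the function
$$G_{k,\alpha}(x)=(-1)^{\sum_{j=1}^k\lfloor x-j\alpha\rfloor}$$
has period $1$ and satisfies $G_{k,\alpha}(x+\alpha)=\chi_{k\alpha}(x)G_{k,\alpha}(x)$. The number $\theta(k,\alpha)=|\int_0^1G_{k,\alpha}|$ is continuous in $\alpha$. If $\alpha$ is rational with denominator $b$, then $G_{k+2b,\alpha}=\pm G_{k,\alpha}$ and $(k+2b)\alpha\equiv k\alpha$ modulo $2$.

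Start with $k_0=2$ and $\alpha_0=1/10$, so that $\theta(k_0,\alpha_0)=0.8$. Given $k_n$ and a rational $\alpha_n$ with denominator $b_n$, put $k_{n+1}=k_n+2b_n$. Choose a rational $\alpha_{n+1}$ close to $\alpha_n$, with denominator $b_{n+1}>2k_{n+1}$. Write $\gamma_n=k_n\alpha_n$ modulo $2$ and $\theta_n=\theta(k_n,\alpha_n)$.

By the remarks above, $(\alpha_n,\gamma_n,\theta_n)$ can be made to converge as fast as we like. We arrange that the limit $(\alpha,\gamma,\theta)$ satisfies

$$|\alpha-\alpha_n|,\ |\gamma-\gamma_n|,\ |\theta-\theta_n|<\frac1{4b_n^2J_n},\qquad J_n=\lceil(n+1)e^{8b_n+1}\rceil.\tag{9}$$

Then $0<\theta\le1$. By (9), $j\alpha\notin\mathbb Z$ for $0<j<b_n$. Since $0<k_n-j<b_n$ when $|j|<k_n$, it also gives $\gamma-j\alpha\notin\mathbb Z$ for such $j$. So $\alpha$ is irrational and $\gamma\notin\mathbb Z\alpha+\mathbb Z$. Let

$$T=T_{\alpha,\gamma},\qquad \phi(x,\sigma)=\theta-\sigma,\qquad w_t=\exp\sum_{i<t}\phi\circ T^i .$$

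**Lemma 6.1** *For every $\xi\in X$ we have $\sum_{t\ge0}w_t(\xi)=\infty$. The same holds for the one-sided limits of the $w_t$ at $\xi$.*

PROOF. Fix $n$ and write $b=b_n$, $J=J_n$, $G=G_{k_n,\alpha_n}$.

First consider $2b$ consecutive points $(x_t,\sigma_t)$ of an orbit of $T_{\alpha_n,\gamma}$. The function $G$ is constant on each arc $[i/b,(i+1)/b)$, and $x_t$ visits each such arc once per period. The functions $\chi_\gamma$ and $\chi_{\gamma_n}$ differ only on an arc shorter than $1/b$. If $x_t$ misses that arc, then $\sigma_t=\pm G(x_t)$ with a fixed sign, and $\sum\sigma_t=\pm2b\theta_n$. Otherwise $x_t$ meets it once per period, so that $\sigma_{t+b}=-\sigma_t$ and $\sum\sigma_t=0$. In both cases the sum of $\phi$ is at least $2b(\theta-\theta_n)$.

Now follow the $T$-orbit of $\xi=(x,\sigma)$ for $J$ stretches of $2b$ steps. Its first coordinate is $t\alpha_n+y_t$, where $y_t=x+t(\alpha-\alpha_n)$. By (9), $y_t$ moves monotonically through a distance less than $1/b$. So it crosses at most two points of the set $\frac1b\mathbb Z\cup(\gamma+\frac1b\mathbb Z)$.

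On all but two stretches, the signs $\sigma_t$ are therefore those of an orbit of $T_{\alpha_n,\gamma}$. On each exceptional stretch the sum of $\phi$ is at least $-4b$. Using (9) again, we get $w_{2bj}(\xi)\ge e^{-8b-1}$ for $1\le j\le J$. Thus $\sum_{t\le2bJ}w_t(\xi)\ge n$. This inequality involves finitely many terms and so passes to one-sided limits. ∎

**Lemma 6.2** *The following statements hold.*

1. *Every forward and every backward orbit of $T$ is dense.*
2. *There is a nonatomic probability measure $m_0$ with $m_0(T(B))=\int_Be^\phi\,dm_0$ for all Borel sets $B$.*
3. *There is an orbit $z_n=T^n(z_0)$, $n\in\mathbb Z$, avoiding the discontinuities, for which the numbers $\rho_n=\exp(-\sum_{i=1}^n\phi(z_{-i}))$ decay exponentially as $n\to\infty$.*

PROOF. An interval exchange without periodic points splits into finitely many invariant finite unions of intervals, on each of which every half orbit is dense [KatHas,1995, section 14.5]. A proper component of $T$ would contain exactly one point over each $x$. It would thus be the graph of a step function $G$ with $G(x+\alpha)=\chi_\gamma(x)G(x)$. If $Z$ is the finite set of jumps of $G$, then $(Z-\alpha)\triangle Z=\{0,\gamma\}$ in $\mathbb R/\mathbb Z$. The left side meets each rotation orbit in an even number of points. This contradicts $\gamma\notin\mathbb Z\alpha+\mathbb Z$, and proves the first item.

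Lift Lebesgue measure to the graphs of $\pm G_{k_n,\alpha_n}$. The lifts are invariant under $T_{\alpha_n,\gamma_n}$. Their weak limits project to Lebesgue measure, so they give no mass to the discontinuities and are $T$-invariant. We obtain invariant measures with $\int\phi=0$ and with $\int\phi=2\theta$. Hence there are ergodic measures $\mu_1,\mu_2$ with
$$\int\phi\,d\mu_1\le0<\int\phi\,d\mu_2 .$$
A $\mu_2$-typical point gives the third item.

For the second item we use Patterson's construction [Pat,1976]. Double the points on the orbits of the discontinuities, so that $T$ becomes a homeomorphism of a compact space on which $\phi$ is continuous. Let $\xi$ be $\mu_1$-typical, and put $\Sigma_t=\sum_{i<t}w_i(\xi)$. By lemma 6.1, $\Sigma_t\to\infty$. The growth is subexponential, so $w_t(\xi)/\Sigma_t\to0$ along a subsequence.

The probability measures
$$\Sigma_t^{-1}\sum_{i<t}w_i(\xi)\,\delta_{T^i\xi}$$
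satisfy the required identity up to an error of total mass $(1+w_t(\xi))/\Sigma_t$. A weak limit $m_0$ along the subsequence satisfies it exactly. An atom at $\eta$ would give $\sum_tw_t(\eta)<\infty$, contrary to lemma 6.1. So $m_0$ is nonatomic and descends to $X$. ∎

PROOF OF THEOREM 1.3. Identify $X$ with $[0,2)$. Then $T$ exchanges at most six intervals, on each of which $\phi$ is constant. The finite measure

$$m=m_0+\sum_{n\ge0}\rho_n\,\delta_{z_{-n}}$$

has full support. It satisfies $m(T(B))=\int_Be^\phi\,dm$ whenever $z_0\notin B$.

Let $I=[0,m(X))$, and let $\pi:I\to X$ be the nondecreasing map that carries Lebesgue measure to $m$. It collapses an interval $W_n$ of length $\rho_n$ to $z_{-n}$, and is injective off the closures of these intervals.

Remove $z_0$ from the exchanged interval that contains it. This leaves at most seven intervals $B$. Each of them corresponds to a subinterval of $I$ of length $m(B)$, and $T(B)$ corresponds to one of length $e^\phi m(B)$. Let $f$ be the increasing affine map from the former onto the latter. The identity for $m$ gives $\pi\circ f=T\circ\pi$ off $W_0$, and $f(W_n)=W_{n-1}$ for $n\ge1$. Finally, let $f$ map $W_0$ affinely and increasingly onto $I$.

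Put $K_0=I\setminus\bigcup_nW_n$ and $K=\overline{K_0}$. Then $K$ is a Cantor set of measure $m_0(X)=1$, and $f(K_0)\subset K_0$. By lemma 6.2, every orbit in $K_0$ is dense in $K$, and none is periodic.

The first return map to $W_0$ has one affine branch onto $W_0$ for each $n\ge0$. This branch has return time $n+1$ and slope $|I|/\rho_n$. These slopes exceed $1$ and grow exponentially, so $|I|/\rho_n\ge\lambda^{n+1}$ for some $\lambda>1$. Every periodic orbit is a concatenation of such returns. This gives the bound on the multipliers.

The rest of $W_0$, a fraction $1/|I|$ of it, is mapped into $K_0$. Since the branches of the return map are affine and onto, the points that return $k$ times have measure $(1-1/|I|)^k|W_0|$. So almost every point is eventually mapped into $K_0$.

It remains to prove exactness. An interval that is not contained in the closure of a single $W_n$ has a nondegenerate image under $\pi$. It then contains some $W_n$, and $f^{n+1}(W_n)=I$. An interval inside some $W_n$ is mapped into $W_0$. Its length is multiplied by at least $\lambda$ at each return, so after finitely many returns it falls under the first case. ∎
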